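\documentclass{article}

\usepackage{amsmath, amssymb, amsthm}

\numberwithin{equation}{section}

\newcommand{\cx}{{\mathbb C}}
\newcommand{\half}{{\mathbb H}}
\newcommand{\zed}{{\mathbb Z}}
\newcommand{\ratls}{{\mathbb Q}}
\newcommand{\reals}{{\mathbb R}}
\newcommand{\proj}{{\mathbb P}}
\newcommand{\GLp}{{\rm GL}_2^+(\reals)}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bG}{\mathbf{G}}

\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Graph}{Graph}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\RE}{Re}
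\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Explicit bounds for non-arithmetic Teichm\"uller curves\\ in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

Each moduli space $\cM_g$ contains only finitely many Teichm\"uller curves whose trace field has
degree three or more. This theorem of Eskin, Filip and Wright \cite{EFW} does not say how many such
curves there are, how large they can be, or which number fields they can involve. In this paper, we
bound their area, their number and the discriminants of their trace fields by explicit, singly
exponential functions of $g$. The same bounds hold for quadratic trace fields, away from the rank
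two loci which are known to contain infinitely many Teichm\"uller curves.

\paragraph{The area of a Teichm\"uller curve.}

Let $\omega$ be a nonzero holomorphic one-form on a Riemann surface $X$ of genus $g\geq 2$, and
suppose that its Veech group $\SL(X,\omega)$ is a lattice in $\SL_2(\reals)$. The $\GLp$-orbit
$\Omega C$ of $(X,\omega)$ is then closed in its stratum, and it projects to the
\emph{Teichm\"uller curve} $C=\half/\SL(X,\omega)$. We measure the area of $C$ in the metric of
curvature $-1$. The traces of the Veech group generate a number field $K$, the \emph{trace field}.
The curve is \emph{arithmetic} if $K=\ratls$ and \emph{algebraically primitive} if
$[K:\ratls]=g$. Our main result is the following.

\begin{theorem}
  \label{thm:main}
  There is an absolute, effectively computable constant $c$ such that every non-arithmetic
  Teichm\"uller curve $C$ in $\cM_g$ satisfies at least one of the following conditions:
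  \begin{itemize}
  \item $\Area(C)\leq g^{cg^4}$.
  \item The trace field of $C$ is quadratic, and $\Omega C$ lies in a four-dimensional affine
    invariant submanifold of rank two which is defined over $\ratls$.
  \end{itemize}
\end{theorem}

The submanifolds in the second condition are the closed, immersed submanifolds of a stratum which
are given in period coordinates by four-dimensional rational subspaces that inject into absolute
cohomology. Examples are $\Omega\cM_2(2)$ and the Prym loci of \cite{McM06} in the minimal strata of
genus three and four. Each such submanifold contains infinitely many Teichm\"uller curves with
quadratic trace field \cite{EFW}, and the areas of these curves are unbounded, as are those of the
arithmetic curves in any genus. So neither exception can be removed.

We call a non-arithmetic Teichm\"uller curve \emph{exceptional} if the second condition fails. Every
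curve with $[K:\ratls]\geq3$ is exceptional.

\paragraph{Counting, discriminants and torsion.}

By \cite{Mo06a}, the Jacobians along $C$ have a factor with real multiplication by an order
$\cO\subset K$. If $C$ is algebraically primitive, then the difference of any two zeros of $\omega$
is torsion in the Jacobian \cite{Mo06b}. Filip \cite[Question~5.1.5]{Fi24} asked for effective bounds
on the number of atypical orbit closures and on arithmetic invariants such as $\disc\cO$. In
\S\ref{sec:counting}, we deduce such bounds for Teichm\"uller curves.

\begin{theorem}
  \label{thm:arith}
  There is an absolute, effectively computable constant $c$ such that $\cM_g$ contains at most
  $g^{cg^5}$ exceptional Teichm\"uller curves. If $C$ is one of them and $d=[K:\ratls]$, then:
  \begin{itemize}
  \item $\disc K\leq \disc\cO\leq g^{cd^2g^4}$.
  \item In each periodic direction, the moduli of the cylinders are proportional to positive
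    integers which are at most $g^{cg^4}$.
  \item If $C$ is algebraically primitive, the difference of two zeros has order at most $g^{cg^5}$
    in the Jacobian.
  \end{itemize}
\end{theorem}

For example, a cubic field of discriminant $D$ can be the trace field of a Teichm\"uller curve only
in genus at least $(\log D)^{1/4-o(1)}$.

The two theorems bound the total area of all exceptional curves in $\cM_g$ by $g^{O(g^5)}$. We show
in Appendix~\ref{sec:lower} that this total is at least $((g-3)/2)!$ for odd $g$. Thus its logarithm
grows polynomially in $g$, and only the degree of the polynomial is in question.

\paragraph{Earlier finiteness theorems.}

Bainbridge and M\"oller \cite{BM12} conjectured that $\cM_3$ contains finitely many algebraically
primitive Teichm\"uller curves, and they proved this for the stratum $\Omega\cM_3(3,1)$ using their
description of the boundary of the real multiplication locus. With Habegger they later proved the
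conjecture \cite{BHM}. Their Diophantine estimates are effective, but they are tied to genus three.

Matheus and Wright \cite{MW} introduced a different approach, based on the flat planes in cohomology
which respect the Hodge decomposition along a Teichm\"uller disk. This approach led to the general
finiteness theorem of \cite{EFW}; see also \cite{LNW}. These proofs rest on the equidistribution
theorems of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, and they give no bounds.

The work closest to ours is that of Baldi and Urbanik \cite{BU}. They reproved the finiteness
theorem using an Ax--Schanuel theorem, and they gave an algorithm which computes the maximal atypical
orbit closures of a given stratum. They remark that in many cases degree bounds can be extracted
from the algorithm. To our knowledge, no estimate in terms of the genus has been obtained for any of
the quantities in Theorems~\ref{thm:main} and~\ref{thm:arith}. Our proof uses neither
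equidistribution nor functional transcendence, and it does not assume the finiteness theorem.

\paragraph{Classification.}

Our bounds are far too large for a computer search, and we do not classify the exceptional curves.
Lee has classified the algebraically primitive curves in $\Omega\cM_g(g-1,g-1)^{\rm hyp}$ for
$g\geq3$ and in $\Omega\cM_g(2g-2)^{\rm hyp}$ for $g\geq5$ \cite{Lee1,Lee2}. We leave open
whether all but finitely many algebraically primitive curves, over all genera $g\geq3$, come from
regular polygons.

\paragraph{Towards the proof of Theorem~\ref{thm:main}.}

In period coordinates, $\Omega C$ is an open subset of a plane $V_1$. Along $\Omega C$, each Galois
conjugate $V_2,\dots,V_d$ of this plane contains the class of a holomorphic form. These are the
planes used by Matheus and Wright. We now forget that they are real and defined over $K$, and we
consider all complex lines in period coordinates along which two further planes (one, if $d=2$)
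contain holomorphic classes. Such lines are trajectories of an algebraic vector field, whose degree
we bound in \S\ref{sec:plane}. A multiplicity estimate of Gabrielov then shows that they sweep out a
variety $Y$ of degree $g^{O(g^4)}$. This use of multiplicity estimates is borrowed from Binyamini
\cite{Bi} and Binyamini--Daw \cite{BD}.

The difficulty is that $C$ might be a curve of huge degree inside a larger component of $Y$. In
\S\ref{sec:local}, we study $Y$ transversally to $C$. The affine group acts \emph{linearly} on the
transversal, so the germ of $Y$ is invariant under the Zariski closure of this group, which contains
$\SL(V_1)\times\dots\times\SL(V_d)$. This leaves two possibilities. In the first, the lines fill out
an open subset of $V_1\oplus V_2$. A computation at a cusp then forces $d=2$, and we obtain the rank
two submanifold. In the second, $V_2$ itself contains a holomorphic class at all nearby points of
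$Y$. In \S\ref{sec:area} we deduce by Galois conjugation that $V_1$ is virtually invariant under the
monodromy of a component of $Y$. We then cut this component down to $C$ by the equation
$\omega\in V_1$, losing only a factor of $g+1$ in the degree for each dimension.

A complication is caused by the space $R$ of classes which are holomorphic along all of $\Omega C$.
It vanishes for algebraically primitive curves, and the argument is easier to follow if one first
supposes that $R=0$.

\paragraph{Notation.}

The genus $g$ is at least two. Every constant implied by $O(\cdot)$ is absolute and effectively
computable. Varieties are over $\cx$. A \emph{plane} is a two-dimensional complex vector space, and a
subspace of a cohomology group is \emph{real} if it is stable under complex conjugation. We write
$\Pol_k$ for the polynomials in $x,y$ of degree at most $k$.

\section{Teichm\"uller curves and real multiplication}
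\label{sec:background}

In this section, we recall the Hodge theory of Teichm\"uller curves and derive two lemmas from it.
From here to the end of \S\ref{sec:area}, we fix a form $(X_0,\omega_0)$ which generates a
Teichm\"uller curve $C$ with trace field $K$ of degree $d\geq2$.

\paragraph{Period coordinates.}

Let $\Sigma$ be the set of zeros of $\omega_0$, and let $m_p$ be the order of the zero $p$. We put
\begin{equation*}
  H=H^1(X_0,\Sigma;\cx),\qquad b=\dim H=2g+|\Sigma|-1<4g.
\end{equation*}
The intersection form pulls back to a pairing $\langle\,,\,\rangle$ on $H$. Its radical $H_{\rm rel}$
is the kernel of the map to absolute cohomology.

We work in the stratum of $(X_0,\omega_0)$ with the zeros labeled. Let $\cT$ be the corresponding
manifold of marked forms, with base point $q_0$. The period map $\Pi\colon\cT\to H$ is a local
biholomorphism. For $q\in\cT$, we let $F(q)\subset H$ be the space of classes of holomorphic
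one-forms on the underlying Riemann surface. It has dimension $g$, varies holomorphically, and is
unchanged when the form $q$ is scaled. It is isotropic, the Hodge norm
$\|\alpha\|^2=\frac{i}{2}\langle\alpha,\bar\alpha\rangle$ is positive definite on it, and
$H=F(q)\oplus\overline{F(q)}\oplus H_{\rm rel}$.

Let $V_1\subset H$ be the plane spanned by $\RE\omega_0$ and $\IM\omega_0$. The period map
identifies the orbit $\cD=\GLp\cdot q_0$ with a connected open subset of $V_1$. Let $\Gamma$ be the
group of orientation preserving affine automorphisms of $(X_0,\omega_0)$ which fix each zero. It acts
compatibly on $\cT$ and on $H$, preserving $\cD$, the pairing and the integral lattice. The quotient
$\Omega C=\cD/\Gamma$ is a smooth, closed, algebraic suborbifold of the stratum.

\paragraph{Conjugate planes.}

We will use the following known facts.

\begin{theorem}[\cite{McM03,Mo06a,Mo06b}]
  \label{thm:known}
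  The field $K$ is totally real, and $V_1$ is defined over $K$. Let $V_1,\dots,V_d$ be its Galois
  conjugates.
  \begin{itemize}
  \item[(i)] The $V_j$ are real, symplectic and pairwise orthogonal.
  \item[(ii)] For each $q\in\cD$ and each $j$, the intersection $V_j\cap F(q)$ is a line.
  \item[(iii)] If $\gamma\in\Gamma$ has an eigenvalue of modulus $\lambda>1$ on $V_1$, then its
    eigenvalues on $H/V_1$ have modulus strictly between $\lambda^{-1}$ and $\lambda$.
  \end{itemize}
\end{theorem}

Note that (ii) concerns relative cohomology, so it includes the torsion theorem of \cite{Mo06b}; see
also \cite{Fi16}. Indeed, M\"oller's results give a map from the surface $q$ to a $d$-dimensional
Abelian variety $A$ with real multiplication by $K$, which sends $\Sigma$ to $0$ and pulls back an
eigenform to the given form. The $V_j$ are the pullbacks of the eigenspaces of $K$ in $H^1(A,0;\cx)$.

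Let $H_j=V_j^\perp$, so that $H=V_j\oplus H_j$, and let $\pi_j$ be the projection onto $V_j$ along
$H_j$. We record a simple observation. Suppose $V\subset H$ is a real subspace with
$V=(V\cap F(q))\oplus(V\cap\overline{F(q)})$. Then
\begin{equation}
  \label{eq:proj}
  \text{the projection onto $V$ along $V^\perp$ preserves $F(q)$.}
\end{equation}
To see this, let $\alpha\in F(q)$ project to $\alpha_1+\bar\alpha_2$ with $\alpha_i\in V\cap F(q)$.
Then $0=\langle\alpha,\alpha_2\rangle=\langle\bar\alpha_2,\alpha_2\rangle$, so $\alpha_2=0$. In
particular, $\pi_j$ preserves $F(q)$ for $q\in\cD$.

\paragraph{The Zariski closure of the affine group.}

Let $G_j\subset\GL(H)$ be the copy of $\SL(V_j)$ which acts trivially on $H_j$. A $G_j$-invariant
subspace of $H$ either contains $V_j$ or is contained in $H_j$. The next lemma is a special case of
known results on the monodromy of affine invariant submanifolds (see \cite{EFW,Fi24}). We include
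the short proof.

\begin{lemma}
  \label{lem:closure}
  The Zariski closure in $\GL(H)$ of any finite index subgroup of $\Gamma$ contains
  $G_1\times\dots\times G_d$.
\end{lemma}

\begin{proof}
  Let $\bG$ be the identity component of the closure. It preserves $V_1$ and $H_1$, and it maps onto
  $\SL(V_1)$. So a Levi subgroup of $\bG$ is a commuting product $L_1L'$, where $L_1$ maps
  isomorphically to $\SL(V_1)$ and $L'$ acts trivially on $V_1$.

  Choose $\gamma\in\Gamma\cap\bG$ as in Theorem~\ref{thm:known}(iii). It has the same eigenvalues on
  $V_1$ and on $H_1$ as its projection to $L_1L'$. If $L_1$ acted nontrivially on $H_1$, then $H_1$
  would contain a summand $\Sym^kV_1\otimes M$, with $k\geq1$ and $M$ a representation of $L'$. Two
  eigenvalues of $\gamma$ on $H_1$ would then have moduli in the ratio $\lambda^{2k}$, contrary to
  (iii). Hence $L_1=G_1$. Since $\bG$ is defined over $\ratls$, it contains every $G_j$.
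\end{proof}

\paragraph{Flat holomorphic classes.}

We define
\begin{equation*}
  R=\bigcap_{q\in\cD}F(q),\qquad \rho=\dim R.
\end{equation*}
This space is $\Gamma$-invariant, so it is $G_j$-invariant. It contains no nonzero real vector, so it
lies in every $H_j$. As the Hodge norm is definite on $R$, we have $\Gamma$-invariant decompositions
\begin{equation*}
  H=R\oplus\bar R^\perp,\qquad \bar R^\perp=V_j\oplus H_j',\qquad\text{where } H_j'=H_j\cap\bar R^\perp.
\end{equation*}

Let $\Gr_j$ denote the germ at $V_j$ of the Zariski closed set
\begin{equation}
  \label{eq:planes}
  \{V\in\Gr(2,H): V\cap F(q)\neq0\text{ for all }q\in\cD\}.
\end{equation}
By the identity theorem, we may replace $\cD$ by any nonempty open subset, both here and in the
definition of $R$.

\begin{lemma}
  \label{lem:tangent}
  The Zariski tangent space of $\Gr_j$ is contained in the subspace $\Hom(V_j,R)$ of
  $\Hom(V_j,H_j)$.
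\end{lemma}

\begin{proof}
  The graph of $\phi\in\Hom(V_j,H_j)$ meets $F(q)$ when the map $1+\phi\colon V_j\to H/F(q)$ has rank
  at most one. Linearizing this condition at $\phi=0$ gives
  $\phi(V_j\cap F(q))\subset F(q)+V_j$. Applying $1-\pi_j$, we see that a tangent vector satisfies
  \begin{equation*}
    \phi(V_j\cap F(q))\subset F(q)\quad\text{for all }q\in\cD.
  \end{equation*}
  The vector space of all $\phi$ with this property is $\Gamma$-invariant. By
  Lemma~\ref{lem:closure}, it is stable under precomposition with $\SL(V_j)$, and hence with
  $\End(V_j)$. Therefore $\phi(V_j)\subset F(q)$ for all $q\in\cD$.
\end{proof}

\section{Complex lines near a Teichm\"uller curve}
\label{sec:local}

In this section, we determine the ways in which $V_1$ can be deformed as a complex plane while
condition (ii) of Theorem~\ref{thm:known} continues to hold.

\paragraph{Configurations.}

Let $J=\{2\}$ if $d=2$, and let $J=\{2,3\}$ if $d\geq3$. A \emph{configuration} is a tuple
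$z=(U,R',(Q_j)_{j\in J})$ of subspaces of $H$ with
\begin{equation*}
  \dim U=2,\qquad \dim R'=\rho,\qquad R'\subset Q_j,\qquad \dim Q_j=\rho+2.
\end{equation*}
We say that $z$ is \emph{adapted} to $q\in\cT$ if $R'\subset F(q)$ and each map $Q_j/R'\to H/F(q)$
has rank at most one. In that case, every plane complementary to $R'$ in $Q_j$ meets $F(q)$
nontrivially. The configuration $z_0=(V_1,R,(V_j\oplus R)_{j\in J})$ is adapted to every point of
$\cD$.

The configurations near $z_0$ are parameterized by the vector space
\begin{equation*}
  A=\Hom(V_1,H_1)\oplus\Hom(R,\bar R^\perp)\oplus\bigoplus_{j\in J}\Hom(V_j,H_j'),
\end{equation*}
where $(a,\beta,(\phi_j))$ corresponds to $U=\Graph(a)$, $R'=\Graph(\beta)$ and
$Q_j=R'\oplus\Graph(\phi_j)$. In this chart, the Zariski closure of $\Gamma$ acts linearly.

Given $q\in\cD$, let $\sigma_q$ be the local inverse of $\Pi$ which sends $\Pi(q)$ to $q$, and write
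$\sigma=\sigma_{q_0}$. Consider the set of $z\in A$ near $0$ which are adapted to $\sigma_q(w+a(w))$
for all $w$ in a small ball about $\Pi(q)$ in $V_1$. This is an analytic set. By the identity
theorem in $w$, its germ at $0$ is independent of the ball and is locally constant in $q$. As $\cD$ is
connected, we obtain a single germ $\cZ\subset A$, and this germ is $\Gamma$-invariant.

\begin{theorem}
  \label{thm:local}
  If $C$ is exceptional, then $Q_2=V_2\oplus R'$ for every configuration in $\cZ$ which is
  sufficiently close to $0$.
\end{theorem}

We prove this at the end of the section, after four lemmas.

\paragraph{Invariant germs.}

We write $G=G_1\times\dots\times G_d$.

\begin{lemma}
  \label{lem:germ}
  Let $Z$ be a $\Gamma$-invariant analytic germ at the origin of $A$ or of $\Hom(V_1,H_1)$. Then $Z$
  has a closed representative in a ball $B$ with the following property. If $z\in Z$, and $\gamma_t$
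  is a smooth path in $G$ starting at the identity with $\gamma_tz\in B$ for all $t$, then
  $\gamma_tz\in Z$ for all $t$.
\end{lemma}

\begin{proof}
  Let $I$ be the ideal of $Z$ in the ring of convergent power series, and let $\mathfrak m$ be the
  maximal ideal. The finite dimensional space $(I+\mathfrak m^k)/\mathfrak m^k$ is
  $\Gamma$-invariant, so it is $G$-invariant by Lemma~\ref{lem:closure}. For $\xi$ in the Lie algebra
  of $G$, it follows that $\xi I\subset\bigcap_k(I+\mathfrak m^k)=I$. Choose generators $f_i$ of $I$
  and a ball on which the relations $\xi f_i=\sum c_{ik}f_k$ hold for $\xi$ in a basis of the Lie
  algebra. The functions $f_i(\gamma_tz)$ then satisfy a linear differential equation with zero
  initial value.
\end{proof}

\begin{lemma}
  \label{lem:finite}
  The projection $z\mapsto a$ is a finite map from $\cZ$ onto a $\Gamma$-invariant analytic germ
  $\cZ_1\subset\Hom(V_1,H_1)$. If $z\in\cZ$ is close to $0$, then any connected subgroup of $G$ which
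  fixes $a$ also fixes $z$.
\end{lemma}

\begin{proof}
  Suppose $z\in\cZ$ has $a=0$. Then $z$ is adapted to all points of an open subset of $\cD$. Hence
  $R'=R$, and $\Graph(\phi_j)$ lies in $\Gr_j$. Since $R\cap H_j'=0$, Lemma~\ref{lem:tangent} shows
  that $0$ is isolated in $\Gr_j\cap\Hom(V_j,H_j')$. So $0$ is isolated in its fiber, which means
  that the projection is a finite map of germs. Its image is then analytic. The last statement
  follows from Lemma~\ref{lem:germ}, because a path in a finite fiber is constant.
\end{proof}

\paragraph{An obstruction at the cusps.}

The next lemma is the reason why cubic fields behave differently from quadratic ones.

\begin{lemma}
  \label{lem:cusp}
  Suppose $d\geq3$. Then there are classes $\omega\in V_1\oplus V_2$, arbitrarily close to
  $\omega_0$, with $V_3\cap F(\sigma(\omega))=0$.
\end{lemma}

\begin{proof}
  Suppose not. By the identity theorem, $V_3$ meets $F(q)$ nontrivially for all $q$ in the connected
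  component $\mathcal N$ of $\Pi^{-1}(V_1\oplus V_2)$ which contains $\cD$. After moving $q_0$ in
  $\cD$, we may assume that $X_0$ is a union of horizontal cylinders and that $\Gamma$ contains a
  multitwist in these cylinders \cite{Ve}.

  Let the $i$th cylinder have core curve $\gamma_i$, width $w_i$ and height $h_i$, and let $\delta_i$
  be a path crossing it upwards from a zero to a zero. Intersection with $\gamma_i$ defines an
  integral class $\gamma_i^*\in H$, equal to one on $\delta_i$ and to zero on the other $\delta_k$. We
  have $\IM\omega_0=\sum h_i\gamma_i^*$. The multitwist acts on $H$ as $1+\nu$, where
  \begin{equation*}
    \nu(u)=\sum_i n_i\,u(\gamma_i)\,\gamma_i^*,
  \end{equation*}
  and the $n_i$ are positive integers with $h_i/(n_iw_i)$ independent of $i$.

  Choose a $K$-rational class $x_1\in V_1$ which is not a multiple of $\IM\omega_0$. Let $x_j\in V_j$
  be its conjugates, and put $y_j=\nu(x_j)$ and $r_i^{(j)}=x_j(\gamma_i)$. The vector $(r_i^{(1)})$ is
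  a nonzero multiple of $(w_i)$, so all the $r_i^{(j)}$ are nonzero real numbers. Thus $x_j,y_j$ is a
  real basis of $V_j$.

  Fix a small real $\epsilon\neq0$, and put $h_i'=h_i+\epsilon n_ir_i^{(2)}>0$. For $s\geq1$, let
  $q_s$ be obtained from $q_0$ by changing the heights of the cylinders to $sh_i'$, keeping the
  horizontal saddle connections and the twists. Then
  \begin{equation*}
    \Pi(q_s)=\RE\omega_0+\sqrt{-1}\,s\,(\IM\omega_0+\epsilon y_2),
  \end{equation*}
  and $q_s\in\mathcal N$. Since the real class $y_3$ is not holomorphic, the surface $q_s$ carries a
  holomorphic form $\theta_s$ of class $x_3+\tau_sy_3$ for some $\tau_s\in\cx$.

  The surfaces $q_s$ are obtained by plumbing one fixed stable curve, with parameters $t_i$ of
  constant argument and modulus $\exp(-2\pi sh_i'/w_i)$. The class $y_3$ vanishes on any Lagrangian
  subspace of homology which contains the $\gamma_i$, so the periods of $\theta_s$ on such a subspace
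  are constant. Hence $\theta_s$ is the restriction of a holomorphic section of the relative
  dualizing sheaf of the plumbing family. The integral of such a section across the $i$th node is its
  residue times $\log t_i$, up to a bounded term; see the proof of \cite[Theorem~4.1]{BM12}. As
  $s\to\infty$, we obtain
  \begin{equation*}
    x_3(\delta_i)+\tau_sn_ir_i^{(3)}=\int_{\delta_i}\theta_s
    =\sqrt{-1}\,s\,r_i^{(3)}\frac{h_i'}{w_i}+o(s).
  \end{equation*}
  So $h_i'/(n_iw_i)$ is independent of $i$, and therefore so is $r_i^{(2)}/w_i$. But then $y_2$ is a
  multiple of $\IM\omega_0\in V_1$, a contradiction.
\end{proof}

\paragraph{Rank two loci.}

When $d=2$, the space $E=V_1\oplus V_2$ is defined over $\ratls$.

\begin{lemma}
  \label{lem:ranktwo}
  Suppose $d=2$, and $E\cap F(\sigma(\omega))$ has dimension at least two for all $\omega\in E$ near
  $\omega_0$. Then $C$ is not exceptional.
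\end{lemma}

\begin{proof}
  Let $\mathcal N$ be the connected component of $\Pi^{-1}(E)$ which contains $\cD$. It is
  $\GLp$-invariant because $E$ is real. We must show that its image in the stratum is closed and
  locally a finite union of linear subspaces. For this it suffices to show that the translates of
  $\mathcal N$ under the mapping class group form a locally finite family.

  Let $\pi=\pi_1+\pi_2$, and choose an integer $k\geq1$ such that $k\pi$ is integral. By the identity
  theorem and \eqref{eq:proj}, $\pi$ preserves $F(q)$ for all $q\in\mathcal N$. Suppose a translate
  $\gamma\mathcal N$ contains a point $q$ of a given compact set. The real, self-adjoint projection
  $\gamma\pi\gamma^{-1}$ kills $H_{\rm rel}$, and it acts on $F(q)$ and on $\overline{F(q)}$ as an
  orthogonal projection for the Hodge norm. So $k\gamma\pi\gamma^{-1}$ is bounded and integral. There
  are therefore finitely many possibilities for $\gamma E$, and each closed submanifold
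  $\Pi^{-1}(\gamma E)$ has finitely many components meeting the compact set.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:local}.}

We first note that if $z\in A$ is fixed by $G_j$, with $j\in J$, then $Q_j=V_j\oplus R'$. Indeed,
$Q_j$ is then $G_j$-invariant and is not contained in $H_j$, so it contains $V_j$.

If $\pi_2a=0$ for all $a\in\cZ_1$ near $0$, then $G_2$ fixes each such $a$. By
Lemma~\ref{lem:finite} it fixes each $z\in\cZ$ near $0$, and the theorem follows. We may thus assume
that there is a sequence $a_k\to0$ in $\cZ_1$ with $\pi_2a_k\neq0$. We will show that $C$ is not
exceptional.

The group $G_2$ moves $\pi_2a_k$ in an unbounded orbit, and it changes neither $(1-\pi_2)a_k$ nor the
determinant of $\pi_2a_k\colon V_1\to V_2$. Fix a small $\epsilon>0$, and move $a_k$ along a path in
$G_2$ until $\|\pi_2a_k\|$ first equals $\epsilon$. By Lemma~\ref{lem:germ}, we remain in $\cZ_1$.
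Passing to a limit in $k$, we find an element of $\cZ_1\cap\Hom(V_1,V_2)$ of norm $\epsilon$ and
determinant zero. The maps $V_1\to V_2$ of rank one form a single $G$-orbit, whose intersection with
a ball about $0$ is a connected manifold. By Lemma~\ref{lem:germ} again, $\cZ_1$ contains every small
map $V_1\to V_2$ of rank one.

Now let $\omega=w+v\in V_1\oplus V_2$ be close to $\omega_0$, with $v\neq0$. There is a small map
$a\colon V_1\to V_2$ of rank one with $a(w)=v$. Choose $z\in\cZ$ above $a$ and close to $0$. Then $z$
is adapted to $\sigma(\omega)$.

Suppose $d\geq3$. The group $G_3$ fixes $a$, so it fixes $z$, and $Q_3=V_3\oplus R'$. Hence $V_3$
meets $F(\sigma(\omega))$ nontrivially. This also holds when $v=0$, and we have contradicted
Lemma~\ref{lem:cusp}.

So $d=2$. The stabilizer of $a$ in $G_1\times G_2$ contains a one-dimensional torus which acts by the
same character on $V_1/\ker a$ and on $a(V_1)$ and which contains $(-1,-1)$. Thus $z$ is fixed by the
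involution which is $-1$ on $E$ and $+1$ on $E^\perp$. It follows that $\phi_2$ takes values in $E$.
The plane $\Graph(\phi_2)\subset E$ meets $F(\sigma(\omega))$ nontrivially. It is close to $V_2$, so
it does not contain the holomorphic class $\omega$. Therefore $E\cap F(\sigma(\omega))$ has dimension
at least two. This also holds when $v=0$, and Lemma~\ref{lem:ranktwo} applies. \qed

\section{Plane models and the Gauss--Manin connection}
\label{sec:plane}

In this section, we construct an algebraic chart for the stratum at $(X_0,\omega_0)$. It involves
$O(g^2)$ variables, and the Gauss--Manin connection in this chart has degree polynomial in $g$. We
estimate only degrees, never coefficients, so the bounds do not depend on $(X_0,\omega_0)$.

\paragraph{Nodal plane curves.}

Let $\ell=4g$. Embedding $X_0$ by a line bundle of degree $\ell$ and projecting generically, we
realize $X_0$ as the normalization of a nodal plane curve of degree $\ell$, with no node in the image
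of $\Sigma$. In general affine coordinates, this curve has an equation $f(x,y)=0$ in which $y^\ell$
has coefficient one. Moreover, it meets the line at infinity in $\ell$ distinct points, none of them
in $\Sigma$, and $f_y\neq0$ on $\Sigma$.

Let $X$ be the normalization of any such curve, and let $D$ be its divisor at infinity. A polynomial
is \emph{adjoint} if it vanishes at the nodes. We recall the classical facts that the nodes impose
independent conditions on $\Pol_{\ell-3}$ and that, for $k\geq0$,
\begin{equation}
  \label{eq:adjoint}
  H^0(X,K_X+kD)=\{h\,dx/f_y : h\in\Pol_{\ell-3+k}\text{ is adjoint}\}.
\end{equation}

\paragraph{A chart for the stratum.}

We take as variables the coefficients of $f$, the coefficients of a polynomial $h\in\Pol_{\ell-3}$,
the coordinates of the nodes and of the points of $\Sigma$, and the slopes of the points at infinity.
We impose the following equations:
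\begin{itemize}
\item $f=f_x=f_y=h=0$ at each node.
\item The points of $\Sigma$ and the points at infinity lie on the curve.
\item $(f_y\partial_x-f_x\partial_y)^kh$ vanishes at $p$, for each $p\in\Sigma$ and $0\leq k<m_p$.
\end{itemize}
These are $O(g^2)$ equations of degree $O(g^2)$ in $O(g^2)$ variables. They define a scheme $S'$
with a point $s_0$ representing $(X_0,\omega_0)$, the one-form being $\omega=h\,dx/f_y$.

\begin{lemma}
  \label{lem:smooth}
  The scheme $S'$ is smooth at $s_0$, and its local classifying map to $\cT$ is a submersion there.
\end{lemma}

\begin{proof}
  The equations in the first two groups have independent differentials, because the nodes are
  nondegenerate and impose independent conditions on $\Pol_{\ell-3}$. They define a smooth variety.
  A line bundle of degree $\ell$ is nonspecial, so the map $X_0\to\proj^2$ extends to any small
  deformation of $X_0$. The map from our variety to the Hodge bundle over the Teichm\"uller space of
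  $(X_0,\Sigma)$ therefore has a local section through $s_0$, so it is a submersion.

  The last group of equations is the pullback of the equations which define the stratum as a
  subscheme of this Hodge bundle. That subscheme is smooth \cite{Po}. Indeed, its tangent space is
  the first hypercohomology of the complex
  $d\colon\cO_{X_0}(-\sum(m_p+1)p)\to K_{X_0}(-\sum m_pp)$, which is $H$.
\end{proof}

We intersect $S'$ with a general affine subspace through $s_0$ to obtain a scheme which is smooth of
dimension $b$ at $s_0$. Let $S$ be a smooth, irreducible, Zariski open neighborhood of $s_0$ in this
intersection which is \'etale over the stratum. We shrink $S$ around $s_0$ whenever convenient; the
degree of the locus removed will play no role. We identify a small analytic neighborhood of $s_0$
with a neighborhood of $q_0$ in $\cT$.

Let $(\cH,\nabla)$ be the flat bundle on $S$ with fibers $H^1(X_s,\Sigma_s;\cx)$, and let
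$F\subset\cH$ be the subbundle of holomorphic classes.

\paragraph{Short functions.}

We call a regular function on $S$ \emph{short} if it is a quotient of two polynomials of degree
$g^{O(1)}$, with denominator nowhere zero on $S$. Consider a matrix of size $g^{O(1)}$ with short
entries and constant rank. Clearing denominators and applying Cramer's rule to a maximal minor which
is nonzero at $s_0$, we see that its kernel has a frame of short vectors. In the same way, a linear
system of size $g^{O(1)}$ with short entries which has a unique solution at each point has a short
solution. We will nest these operations only a bounded number of times.

\begin{prop}
  \label{prop:connection}
  There are a frame $\theta_1,\dots,\theta_b$ of $\cH$, whose first $g$ elements span $F$, and vector
  fields $\xi_1,\dots,\xi_b$ on $S$ with short coefficients, such that $\nabla_{\xi_i}\omega=\theta_i$
  and each $\nabla_{\xi_i}$ has a short matrix in this frame.
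\end{prop}

\begin{proof}
  By Lemma~\ref{lem:smooth}, the tangent bundle of $S$ is the kernel of the Jacobian matrix of its
  equations, so it has a short frame.

  Consider the forms $k\,dx/f_y$, with $k\in\Pol_{\ell-1}$ adjoint, which have no residues. The
  residue at a point at infinity is linear in $k$ with short coefficients. Indeed, in the coordinates
  $u=1/x$ and $y/x$, the form is $du/u^2$ times a regular quotient of two polynomials of degree
  $O(g)$, and the residue is the derivative of this quotient along the curve. By \eqref{eq:adjoint},
  these forms make up a bundle of rank $g+\ell$, which thus has a short frame.

  Each such form defines a class in $H^1(X,\Sigma;\cx)$. The class is zero exactly when the form is
  $d\psi$ with $\psi\in H^0(X,D-\Sigma)$. Since $\ell-|\Sigma|>2g-2$, the latter space has dimension
  $\ell-|\Sigma|-g+1$. So the classes span a space of dimension $b$, which is all of
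  $H^1(X,\Sigma;\cx)$. We take a short frame of the holomorphic forms and complete it, using elements
  of the frame above, to forms $\theta_1,\dots,\theta_b$ whose classes are a frame of $\cH$.

  Let $\partial$ be a short vector field, and let $\theta$ be one of the $\theta_i$. We differentiate
  with $x$ held fixed, so that $\partial y=-(\partial f)/f_y$. Then $\partial\theta=k\,dx/f_y^3$ for a
  polynomial $k$ of degree $O(g)$ with short coefficients. Write
  $\nabla_\partial\theta=\sum c_i\theta_i$ in $\cH$. Differentiating the periods of $\theta$, and
  taking into account the motion of $\Sigma$, we find a meromorphic function $\psi$ on $X$ with
  \begin{equation}
    \label{eq:GM}
    \sum_i c_i\theta_i-\partial\theta=d\psi,\qquad
    \psi(p)=\frac{\theta}{dx}(p)\,\partial(x(p))\quad\text{for }p\in\Sigma.
  \end{equation}
  Conversely, \eqref{eq:GM} determines the $c_i$ and $\psi$.

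  A local primitive of $\partial\theta$ is obtained by differentiating a local primitive of $\theta$
  with $x$ held fixed. Its poles are thus bounded by the sum of $D$ and the ramification divisor of
  $x$, and the same holds for $\psi$. Hence $\psi\,dx\in H^0(X,K_X+3D)$. By \eqref{eq:adjoint}, we have
  $\psi=k'/f_y$ for a unique $k'\in\Pol_\ell$ with no term $y^\ell$. We multiply the first equation of
  \eqref{eq:GM} by $f_y^3/dx$ and take the remainder modulo $f$, which is monic in $y$. This turns
  \eqref{eq:GM} into a linear system for the $c_i$ and $k'$, of size $g^{O(1)}$, with short entries and
  a unique solution. So the $c_i$ are short.

  Finally, $\omega$ is a short combination of $\theta_1,\dots,\theta_g$, so the map
  $\partial\mapsto\nabla_\partial\omega$ has a short matrix. This map is the derivative of $\Pi$, so
  it is invertible, and we let $\xi_i$ be the preimage of $\theta_i$.
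\end{proof}

\section{Bounding the area}
\label{sec:area}

In this section, we prove Theorem~\ref{thm:main}. We assume throughout that $C$ is exceptional.

\paragraph{The variety of lines.}

Let $P$ be the variety of tuples
\begin{equation*}
  \bigl(s,\ \eta,\ \alpha_1,\dots,\alpha_\rho,\ (u_j,u_j')_{j\in J}\bigr),
\end{equation*}
where $s\in S$ and the other entries lie in $\cH_s$. We require that $\omega,\eta$ be linearly
independent, and likewise $\alpha_1,\dots,\alpha_\rho,u_j,u_j'$ for each $j$. The frame $(\theta_i)$
embeds $P$ as a locally closed subvariety of $\cx^N$ with $N=O(g^2)$. A point of $P$ determines a
configuration in $\cH_s$, where $U$ is spanned by $\omega$ and $\eta$, the space $R'$ is spanned by
the $\alpha_i$, and $Q_j$ is spanned by $R'$, $u_j$ and $u_j'$. The condition that this configuration
be adapted to $s$ is given by polynomials of degree at most two.

Let $v$ be the vector field on $P$ which moves $s$ in the direction $\sum\eta_i\xi_i$, where
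$\eta=\sum\eta_i\theta_i$, and which moves the other entries by parallel transport. Along a
trajectory of $v$, the class of the one-form moves on the line $\omega+t\eta$, and the configuration
is constant. By Proposition~\ref{prop:connection}, after multiplying by a nowhere vanishing function,
$v$ is the restriction of a polynomial vector field on $\cx^N$ of degree $g^{O(1)}$. It has no zeros
on $P$.

We define $Y\subset P$ to be the set of points such that the configuration is adapted to $s$ along
the whole germ of the trajectory. To bound its degree, we use the following estimate.

\begin{theorem}[{\cite[Theorem~3]{Ga}}]
  \label{thm:gabrielov}
  Let $v$ be a polynomial vector field on $\cx^N$ of degree at most $m\geq1$, and let $\Phi$ be a
  polynomial of degree at most $n\geq N-1$. Suppose $\Phi$ does not vanish identically on the
  trajectory through a point where $v\neq0$. Then its order of vanishing there, along the trajectory,
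  is at most
  \begin{equation*}
    2^{2N-1}\sum_{k=1}^N\bigl(n+(k-1)(m-1)\bigr)^{2N}.
  \end{equation*}
\end{theorem}

If $T$ is an irreducible variety with a finite morphism to $P$, we define $\deg T$ to be the number of
points of $T$ lying over a general affine subspace of $\cx^N$ of codimension $\dim T$.

\begin{prop}
  \label{prop:degreeY}
  The set $Y$ is Zariski closed in $P$, and each of its irreducible components has degree at most
  $g^{O(g^4)}$.
\end{prop}

\begin{proof}
  By Theorem~\ref{thm:gabrielov}, $Y$ is cut out in $P$ by the derivatives $v^k\Phi$ with
  $k\leq g^{O(g^2)}$, where $\Phi$ runs over the equations for being adapted. Adding the equations of
  $S$, we see that $Y$ is a Zariski open subset of an algebraic set in $\cx^N$ defined by polynomials
  of degree $g^{O(g^2)}$. By B\'ezout's inequality, each component has degree at most the $N$th power
  of this number.
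\end{proof}

\paragraph{Monodromy.}

Let $y_0\in P$ be a point over $s_0$ with $\eta=\bar\omega_0$ and with configuration $z_0$. Moving $s$
in $\cD$ and the other entries by parallel transport, we obtain a smooth surface germ $\Theta\subset Y$
at $y_0$. It maps isomorphically to the germ of $\cD$ at $q_0$.

Let $y\in Y$ be close to $y_0$, and transport its configuration to $H$. This configuration is adapted
to $\sigma(\omega+t\eta)$ for small $t$. Since scaling the form does not change $F$, it is adapted to
the image under $\sigma$ of an open subset of $U$, so it lies in $\cZ$. Theorem~\ref{thm:local} now
gives
\begin{equation}
  \label{eq:V2}
  V_2\cap F_y\neq0\quad\text{for all $y\in Y$ near $y_0$.}
\end{equation}

\begin{prop}
  \label{prop:monodromy}
  There are a normal irreducible variety $T$, finite over $P$, and an irreducible analytic germ
  $\widetilde\Theta$ at a point $t_0\in T$ which maps onto $\Theta$, such that:
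  \begin{itemize}
  \item $\deg T\leq g^{O(g^4)}$.
  \item The projection $\pi_1$ of the fiber $\cH_{t_0}=H$ extends to a flat endomorphism of $\cH$ over
    $T$, which preserves $F$ at every point.
  \end{itemize}
\end{prop}

\begin{proof}
  Let $\widetilde Y$ be the normalization of an irreducible component of $Y$ containing $\Theta$.
  Choose an irreducible germ $\widetilde\Theta\subset\widetilde Y$, at a point $\tilde y_0$, which maps
  onto $\Theta$. Let $\bG\subset\GL(H)$ be the Zariski closure of the monodromy group of
  $(\widetilde Y,\tilde y_0)$. It preserves the pairing and is defined over $\ratls$. Let $\mathfrak g$
  be its Lie algebra.

  The universal cover of $\widetilde Y$ is normal and connected, so it is irreducible. By
  \eqref{eq:V2}, the flat plane $V_2$ therefore meets $F$ nontrivially at every point of this cover.
  In particular, each monodromy translate of $V_2$ meets $F$ nontrivially along $\widetilde\Theta$, so
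  it lies in the set \eqref{eq:planes}. That set is Zariski closed, so it contains $\bG\cdot V_2$, and
  Lemma~\ref{lem:tangent} gives $\mathfrak gV_2\subset V_2\oplus R$. Both $\mathfrak g$ and $V_2$ are
  real, and $R\cap\bar R=0$. Hence
  \begin{equation*}
    \mathfrak gV_2\subset(V_2\oplus R)\cap(V_2\oplus\bar R)=V_2.
  \end{equation*}
  By Galois conjugation, $\mathfrak gV_1\subset V_1$. Thus the identity component $\bG^0$ preserves
  $V_1$ and all its $\bG$-translates.

  The Zariski closure of $\widetilde\Theta$ is an irreducible variety which maps dominantly to
  $\Omega C$. The image of its fundamental group therefore has finite index in the orbifold
  fundamental group of $\Omega C$. By Lemma~\ref{lem:closure}, $\bG^0$ contains $G_1$. A translate of
  $V_1$ is then $G_1$-invariant, so it is either equal or orthogonal to $V_1$. It follows that the
  translates are pairwise orthogonal symplectic planes, and there are at most $g$ of them. Let
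  $T\to\widetilde Y$ be the \'etale cover defined by the stabilizer of $V_1$, and lift
  $\widetilde\Theta$ to its base point $t_0$. Then $\deg T\leq g^{O(g^4)}$ by
  Proposition~\ref{prop:degreeY}. The monodromy of $T$ preserves $V_1$ and $V_1^\perp$, so $\pi_1$
  extends to a flat endomorphism.

  It remains to see that $\pi_1$ preserves $F$. We use the theorem of the fixed part \cite{SZ}: if a
  global flat section of an admissible variation of mixed Hodge structure over a smooth connected
  algebraic curve lies in a step of the Hodge filtration at one point, then it does so at every point.
  The variation $\End\cH$ is of geometric origin, hence admissible, and the zeroth step of its Hodge
  filtration consists of the endomorphisms preserving $F$. By \eqref{eq:proj}, $\pi_1$ preserves $F$
  at $t_0$. We conclude by joining any point of $T$ to $t_0$ by an irreducible curve.
\end{proof}

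On $T$, the class $\pi_1\omega$ is therefore represented by a holomorphic form $h'\,dx/f_y$, with
$h'\in\Pol_{\ell-3}$. The Gauss--Manin connection has regular singularities, so its global flat
endomorphisms are algebraic \cite{De}. As $T$ is normal, the coefficients of $h'$ are regular
functions on $T$. The equation $h'=h$ says that the relative class of $\omega$ lies in $V_1$, and it
holds on $\widetilde\Theta$. To impose this equation on $T$, we must control the degree of $h'$.

\paragraph{The Hodge bundle along a curve.}

Let $B$ be a smooth, connected, projective curve with a morphism from a Zariski open subset to $S$.
Let $\Delta$ be an effective divisor on $B$ which bounds the poles of all coordinates of this
morphism. Let $\varpi\colon\cX\to B$ be a smooth projective model of the induced family of curves,
and put $\cE=\varpi_*\omega_{\cX/B}$. We let $\cL\subset\cE$ be the line subbundle which is generically
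spanned by $\omega$.

\begin{lemma}
  \label{lem:hodge}
  The map $k\,dx/f_y\mapsto k$ embeds $\cE$ in $\cO_B(\Delta)\otimes\Pol_{\ell-3}$, and
  \begin{equation*}
    -g\deg\Delta\leq\deg\cL\leq\deg\Delta.
  \end{equation*}
\end{lemma}

\begin{proof}
  Let $\Delta_f\leq\Delta$ be the least divisor which bounds the poles of the coefficients of $f$. The
  equation $f=0$ defines a reduced, irreducible surface $\cX'\subset B\times\proj^2$, and we may take
  $\cX$ to be a resolution of $\cX'$. By adjunction, $\omega_{\cX'/B}$ is the restriction of
  $\cO_B(\Delta_f)\boxtimes\cO(\ell-3)$. Its direct image on $B$ is
  $\cO_B(\Delta_f)\otimes\Pol_{\ell-3}$, where $k$ corresponds to the residue $k\,dx/f_y$. The direct
  image of $\omega_\cX$ on $\cX'$ is contained in $\omega_{\cX'}$. This gives the embedding, and with
  it the upper bound.

  The saturation $\cE'$ of $\cE$ in $\cO_B(\Delta)\otimes\Pol_{\ell-3}$ has rank $g$, so it has degree
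  at most $g\deg\Delta$. By Fujita's theorem \cite{Fu}, $\deg\cE\geq0$. Hence $\cE'/\cE$ has length at
  most $g\deg\Delta$. Now $h$ is a nonzero global section of $\cE'$, and $\cL$ contains
  $\cO_Bh\cap\cE$, which has colength at most $g\deg\Delta$ in $\cO_Bh$. The lower bound follows.
\end{proof}

Let $T'\subset T$ be an irreducible closed subvariety of positive dimension. The preimage in $T'$ of a
general affine subspace of codimension $\dim T'-1$ is a curve. We call the smooth projective models
$B$ of its irreducible components the \emph{curve sections} of $T'$. On each we take $\Delta$ to be
the polar divisor of a general linear function on $\cx^N$. The degrees of these divisors sum to
$\deg T'$.

\begin{lemma}
  \label{lem:cut}
  Let $\psi$ be a coefficient of $h-h'$ which does not vanish identically on $T'$. Then each
  irreducible component of $\{\psi=0\}\subset T'$ has degree at most $(g+1)\deg T'$.
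\end{lemma}

\begin{proof}
  Let $B$ be a curve section, and let $B^\circ\subset B$ be the open set which maps to $T'$. It
  suffices to show that $\psi$ has at most $(g+1)\deg\Delta$ zeros on $B^\circ$.

  Consider a holomorphic family of one-forms $\alpha_t$ over a punctured disk in $B$. It extends to a
  section of $\cE$ exactly when the two-form $\alpha_t\wedge dt$ is locally square integrable on $\cX$,
  that is, when $\|\alpha_t\|^2$ is integrable near the puncture. Since $\pi_1$ is real and
  self-adjoint, it acts on each fiber of $F$ as an orthogonal projection for the Hodge norm. Hence
  $1-\pi_1$ extends to an endomorphism of $\cE$.

  We compose this endomorphism with the embedding of Lemma~\ref{lem:hodge} and take the chosen
  coefficient. This gives a nonzero map $\cL\to\cO_B(\Delta)$ which sends $\omega$ to $\psi$. Over
  $B^\circ$, the section $\omega$ generates $\cL$ and the divisor $\Delta$ is trivial. So $\psi$ has at
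  most $\deg\Delta-\deg\cL\leq(g+1)\deg\Delta$ zeros there.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:main}.}

Start with $T'=T$. As long as $h'$ is not identically equal to $h$ on $T'$, apply Lemma~\ref{lem:cut}
and replace $T'$ by a component of $\{\psi=0\}$ which contains $\widetilde\Theta$. After at most $N$
steps, we reach an irreducible variety $T'\supset\widetilde\Theta$ on which $h'=h$, with
\begin{equation*}
  \deg T'\leq(g+1)^N\deg T\leq g^{O(g^4)}.
\end{equation*}
Near $t_0$, the class of $\omega$ lies in $V_1$ at all points of $T'$, so these points map to $\cD$.
Since $T'$ is irreducible and $\Omega C$ is algebraic, all of $T'$ maps to $\Omega C$. This map is
dominant because $T'$ contains $\widetilde\Theta$. Hence some curve section $B$ of $T'$ has a
nonconstant map to $C$, and its divisor satisfies $\deg\Delta\leq g^{O(g^4)}$.

Let $C_1\to C$ be a finite orbifold cover over which the family of curves exists and has semistable
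reduction at the cusps. By \cite{Mo06a}, the square of the line bundle spanned by $\omega$ in the
extended Hodge bundle is the logarithmic canonical bundle of $\overline{C_1}$. This line bundle
therefore has degree $\Area(C_1)/4\pi$. Choose a finite cover $B_1\to B$, of degree $k$ say, over which
our family is the pullback of the family on $\overline{C_1}$. For semistable families the Hodge bundle
commutes with base change. Applying Lemma~\ref{lem:hodge} to $B_1$, we obtain
\begin{equation*}
  k\deg\Delta\ \geq\ \deg(B_1\to\overline{C_1})\,\frac{\Area(C_1)}{4\pi}
  \ =\ \deg(B_1\to\overline{C})\,\frac{\Area(C)}{4\pi}\ \geq\ k\,\frac{\Area(C)}{4\pi}.
\end{equation*}
So $\Area(C)\leq4\pi\deg\Delta\leq g^{O(g^4)}$. \qed

\section{Counting and arithmetic invariants}
\label{sec:counting}

In this section, we derive Theorem~\ref{thm:arith} from the bound on the area. The idea of recovering
a Veech surface from two transverse cylinder decompositions of bounded complexity goes back to
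Thurston and Veech \cite{Ve}. It is used to prove finiteness in \cite{SW} and \cite{BM12}, and we need
only keep track of the constants.

\paragraph{Two multitwists.}

Let $(X,\omega)$ generate a Teichm\"uller curve $C$ in $\cM_g$, and fix a periodic direction.

\begin{lemma}
  \label{lem:twists}
  After applying an element of $\SL_2(\reals)$ which makes the given direction horizontal, there is a
  number $0<t\leq(8g)!\Area(C)$ such that
  $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and
  $\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$ are the derivatives of multitwists in
  the horizontal and the vertical cylinders.
\end{lemma}

\begin{proof}
  Take the largest open horoball at the given cusp which is disjoint from its other translates under
  the Veech group. It is tangent to one of them, and its image in $C$ has area $a\leq\Area(C)$. We
  normalize so that these two horoballs are based at $\infty$ and $0$ and touch at $\sqrt{-1}$. Up to
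  sign, their stabilizers are then generated by
  $\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$ and
  $\left(\begin{smallmatrix}1&0\\a&1\end{smallmatrix}\right)$. There are fewer than $8g$ separatrices
  in each direction. The $(8g)!$-th power of a corresponding affine map fixes all those in its
  invariant direction, so it is a multitwist.
\end{proof}

Let $w_i,h_i$ be the widths and heights of the horizontal cylinders, and let $w_k',h_k'$ be those of
the vertical cylinders. There are at most $3g-3$ of each. Let $I_{ik}$ be the intersection numbers of
the core curves. The twist numbers $n_i=th_i/w_i$ and $n_k'=th_k'/w_k'$ are positive integers. Since
$w_i=\sum_kI_{ik}h_k'$ and $w_k'=\sum_iI_{ik}h_i$, we have
\begin{equation}
  \label{eq:PF}
  th_i=n_i\sum_kI_{ik}h_k',\qquad th_k'=n_k'\sum_iI_{ik}h_i.
\end{equation}
Keeping one term of each sum and multiplying, we obtain
\begin{equation}
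  \label{eq:bound}
  n_in_k'I_{ik}^2\leq t^2.
\end{equation}

\paragraph{Proof of Theorem~\ref{thm:arith}.}

If $C$ is exceptional, then $t\leq g^{O(g^4)}$ by Theorem~\ref{thm:main}. Each horizontal cylinder
meets a vertical one, so $n_i\leq t^2$ by \eqref{eq:bound}. The periodic direction was arbitrary, so
this proves the statement on moduli.

The two decompositions tile $X$ by rectangles of size $h_k'\times h_i$. Replacing these by rectangles
of size $n_k'\times n_i$ gives a square-tiled surface of genus $g$, which by \eqref{eq:bound} has at
most $9g^2t^2$ squares. This surface determines the gluing pattern and the numbers $I_{ik}$, $n_i$ and
$n_k'$. By \eqref{eq:PF} and the Perron--Frobenius theorem, it then determines $(h_i,h_k')$ up to
scale, and hence it determines $C$. A square-tiled surface with at most $M$ squares is specified by one
of $g^{O(g)}$ horizontal cylinder diagrams, together with $O(g)$ integers between $0$ and $M$ giving
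the lengths of the saddle connections, the heights and the twists. So there are at most $g^{O(g^5)}$
exceptional curves.

The product $\gamma$ of the two multitwists has a hyperbolic derivative of trace $2+t^2$, so
$K=\ratls(t^2)$ by \cite{KS}. By \eqref{eq:PF}, $t^2$ is the spectral radius of a nonnegative integer
matrix. It is thus an algebraic integer whose conjugates have modulus at most $t^2$. The integral
endomorphism $\gamma+\gamma^{-1}$ acts on each $V_j$ by the corresponding conjugate of $2+t^2$, so
$\cO$ contains $\zed[t^2]$. Therefore
\begin{equation*}
  \disc K\leq\disc\cO\leq(2t^2)^{d(d-1)}\leq g^{O(d^2g^4)}.
\end{equation*}

Finally, suppose $d=g$, so that every holomorphic class lies in $\bigoplus V_j$. Let $\chi\in\zed[x]$
be the characteristic polynomial of $\gamma$ on this space, and let $\delta$ be a path from a zero $p$
to a zero $p'$. As $\gamma$ fixes the zeros, the integral relative cycle $\chi(\gamma)\delta$ has
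boundary $\chi(1)(p'-p)$. Every holomorphic form integrates to zero over it, so $\chi(1)$ annihilates
$p'-p$ in the Jacobian. Since $|\chi(1)|=|N^K_\ratls(t^2)|$ lies between $1$ and $t^{2g}$, the order of
$p'-p$ is at most $g^{O(g^5)}$. \qed

\appendix

\section{A lower bound from covers of the heptagon}
\label{sec:lower}

In this appendix, we show that the total area of the exceptional curves grows at least
factorially along the odd genera.

\begin{prop}
  For $g=2n+1$, the Teichm\"uller curves in $\cM_g$ with trace field $\ratls(\cos(2\pi/7))$ have total
  area at least $(n-1)!$.
\end{prop}

\begin{proof}
  Let $(X,\omega)$ be the double regular heptagon. It has genus three and the stated trace field, and
  its Teichm\"uller curve is the $(2,7,\infty)$ orbifold, of area $5\pi/7>2$ \cite{Ve}. The fundamental
  group of $X$ surjects onto a free group on two generators. Sending one generator to the cycle
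  $(1\,2\cdots n)$ and the other to an arbitrary permutation, we obtain $n!$ distinct subgroups of
  index $n$. So $X$ has at least $(n-1)!$ nonisomorphic connected unramified covers of degree $n$, each
  of genus $2n+1$.

  Each cover has $(X,\omega)$ as its unique primitive quotient \cite{Mo06b}, and $(X,\omega)$ has no
  nontrivial translation automorphism. Hence distinct covers are distinct translation surfaces. Two of
  them generate the same Teichm\"uller curve exactly when they lie in the same $\SL(X,\omega)$-orbit,
  and the Veech group of a cover is its stabilizer in $\SL(X,\omega)$. Allowing for the element $-1$,
  an orbit of size $k$ gives a Teichm\"uller curve of area at least $(k/2)(5\pi/7)>k$. We conclude by
  summing over the orbits.
\end{proof}

\end{document}
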